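\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathsf V}
\newcommand{\e}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\lin}{\operatorname{Lin}}
\newcommand{\PL}{\mathcal V}

\title{The extremals of Lorentzian polynomials, and of Stanley's inequalities for posets and matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the equality cases of the Alexandrov--Fenchel-type inequality satisfied by an arbitrary Lorentzian polynomial along arbitrary nonnegative directions. No geometric realization is assumed. Equality is governed by a local condition, together with one linear equation for each critical block. We deduce the extremals of Stanley's inequalities for all matroids with any number of side constraints, and of the whole family of Stanley and Kahn--Saks inequalities for posets, with any number of fixed elements and any pair of gaps. For posets, equality forces the ratio $\frac12$, $1$ or $2$ in the supercritical case, while the critical case admits arbitrarily large ratios.
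\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Equality in log-concavity}
Stanley \cite{Sta} derived two families of log-concave sequences from the Alexandrov--Fenchel inequality, one counting linear extensions of a poset and one counting bases of a regular matroid, and he asked when these inequalities are equalities. Ma and Shenfeld \cite{MS} answered the poset question by translating the extremal theory of convex polytopes, due to Shenfeld and van Handel \cite{SvH}, into combinatorics. They also pointed to a larger problem. Many recent log-concavity theorems concern objects that need not come from convex bodies or varieties, and a theory of extremals was missing for them.

Lorentzian polynomials \cite{BH} are a common source of such theorems. We characterize their extremals (Theorem \ref{thm:main}) and apply the result to both of Stanley's families. We begin with the applications.

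\subsection{The inequalities of Stanley and Kahn--Saks}
Let $P$ be a finite poset with a chain $x_0<\dots<x_k$, $k\ge1$, whose elements we call \emph{pins}. Let $\hat P$ be $P$ with a new least element $\hat0$ and a new greatest element $\hat1$. We read a linear extension of $\hat P$ around a circle, by gluing $\hat0$ and $\hat1$ into one element $\omega$. Put
\[
Y:=(P\setminus\{x_0,\dots,x_k\})\cup\{\omega\},\qquad d:=|Y|.
\]
The pins cut the circle into $k+1$ \emph{gaps}. For $i\ge1$, gap $i$ lies between $x_{i-1}$ and $x_i$, and gap $0$ is the one that contains $\omega$. Let $N(g_0,\dots,g_k)$ be the number of linear extensions with $g_i$ elements of $Y$ in gap $i$.

Fix a nonnegative integer vector $g$ with sum $d-2$, and set $N_{ij}:=N(g+\e_i+\e_j)$. The Alexandrov--Fenchel inequality gives (see Section \ref{sec:posets})
\begin{equation}\label{eq:poset}
N_{ij}^2\ge N_{ii}N_{jj}.
\end{equation}
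\emph{Stanley's setting} is the case where $x_0$ and $x_k$ are the least and greatest elements of $P$, and $g_0=1$. There, $j=i+1$ gives the inequalities studied in \cite{MS}. The case $k=1$ is the Kahn--Saks inequality \cite{KS}, whose extremals were found by van Handel, Yan and Zeng \cite{vHYZ}.

Call $a\in\R^{k+1}$ \emph{null} if $\sum_ia_iN_{ij}=0$ for every $j$. When $N_{jj}>0$, equality holds in \eqref{eq:poset} if and only if $\e_i-t\e_j$ is null for some $t$ (Lemma \ref{lem:hyp}). We describe all null vectors, under the standing assumption that the matrix $(N_{ij})$ is nonzero.

\subsection{The extremals for posets}
Two notions are needed.

\begin{definition}\label{def:contact}
Let $v$ cover $u$ in $\hat P$, where $u,v$ are not both pins. Let $N^{uv}(g')$ count the linear extensions in which $v$ immediately follows $u$, and whose gap sizes become $g'$ when $u,v$ are merged into one element (a pin, if one of them is a pin). Set $W_{uv}:=\sum_jN^{uv}(g+\e_j)$. We call $uv$ a \emph{contact} if $W_{uv}>0$.
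\end{definition}

\begin{definition}\label{def:posetblocks}
Let $\beta_0:=Y\setminus\{y:x_0<y<x_k\}$, and for $i\ge1$ let $\beta_i:=\{y\in Y\setminus\{\omega\}:y\not<x_{i-1},\ y\not>x_i\}$. These are the elements that can lie in gap $i$. The \emph{slack} of $J\subseteq\{i:g_i>0\}$ is $|\beta_J|-\sum_{i\in J}g_i$, where $\beta_J:=\bigcup_{i\in J}\beta_i$. Let $J_0$ be the largest set of slack $0$, which may be empty. The \emph{blocks} are the sets $\beta_J\setminus\beta_{J_0}$, where $J$ is maximal among the sets of slack $1$ that contain $J_0$. We call $(P,g)$ \emph{supercritical} if there are no blocks, and \emph{critical} otherwise.
\end{definition}

For $a\in\R^{k+1}$ put $L(a):=a_0+\dots+a_k$. An \emph{$a$-motion} is a function $\Delta:\hat P\to\R$ with
\[
\Delta(x_m)=a_1+\dots+a_m\quad(0\le m\le k),\qquad \Delta(\hat1)-\Delta(\hat0)=L(a).
\]
It assigns velocities to the elements so that gap $i$ widens at rate $a_i$.

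\begin{theorem}[\textbf{Supercritical extremals for posets}]\label{thm:posetsup}
Let $(P,g)$ be supercritical, and let $i\ne j$ satisfy $N_{ii}N_{jj}>0$. The following are equivalent.
\begin{enumerate}[(i)]
\item $N_{ij}^2=N_{ii}N_{jj}$.
\item $N_{ii}=tN_{ij}=t^2N_{jj}$ for some $t\in\{\frac12,1,2\}$.
\item For some $t$ there is an $(\e_i-t\e_j)$-motion with $\Delta(u)=\Delta(v)$ for every contact $uv$.
\end{enumerate}
In Stanley's setting, only $t=1$ occurs.
\end{theorem}

The three ratios in (ii) are those found for $k=1$ in \cite{vHYZ}, and the ratio is always $1$ in the situation of \cite{MS}. Neither restriction survives in general.

\begin{example}\label{ex:ratio}
Take pins $x_0<x_1<x_2<x_3$, an integer $p\ge1$, and further elements subject only to
\[
x_1<y_1<\dots<y_p<x_2,\quad x_3<z_1<\dots<z_p,\quad x_0<u<y_1,\quad x_1<u'<x_3,\quad w<x_1,\quad x_2<w'.
\]
Let $g=(p+2,0,p+1,0)$. Gap $2$ must release exactly one of $u,u'$, and gap $0$ exactly one of $w,w'$. The elements $u,w$ go to gap $1$, and $u',w'$ go to gap $3$. Releasing $u$ leaves $p+1$ orders in gap $2$, and releasing $u'$ leaves one. The same holds for $w,w'$ in gap $0$. Hence
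\[
N_{11}=2(p+1)^2,\qquad N_{13}=2(p+1),\qquad N_{33}=2,
\]
and \eqref{eq:poset} is an equality with ratio $p+1$. Here $\beta_0$ and $\beta_2$ are blocks.
\end{example}

The explanation is that an element of a block may have two velocities. We regard $\hat0$ and $\hat1$ as lying in a block when $\omega$ does. A \emph{split $a$-motion} is a pair of functions $\Delta^\pm:\hat P\to\R$ that agree outside the blocks, equal $a_1+\dots+a_m$ at $x_m$, and satisfy $\Delta^-(\hat1)-\Delta^+(\hat0)=L(a)$ if $\omega$ lies in no block.

\begin{theorem}[\textbf{Extremals for posets}]\label{thm:poset}
A vector $a$ is null if and only if there is a split $a$-motion with the following two properties.
\begin{enumerate}[(i)]
\item $\Delta^+(u)=\Delta^-(v)$ for every contact $uv$ whose ends do not lie in a common block.
\item Every block $F$ is balanced, that is,
\[
\sum_{u\in F,\ v\notin F}W_{uv}\Delta^+(u)-\sum_{u\notin F,\ v\in F}W_{uv}\Delta^-(v)+1_{\{\omega\in F\}}\,L(a)\sum_vW_{\hat0v}=0.
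\]
\end{enumerate}
\end{theorem}

\subsection{The extremals for matroids}
Let $M$ be a matroid of rank $d$ on $E$, with rank function $\rho$. Fix disjoint sets $R,Q,T_1,\dots,T_k\subseteq E$ and positive integers $n_1,\dots,n_k$, and put $m:=d-\sum_in_i$. Let $B_j$ count the bases with $j$ elements in $R$, $m-j$ in $Q$, and $n_i$ in each $T_i$. Put $b_j:=B_j/\binom mj$. Stanley \cite{Sta} for regular matroids, and Yan \cite{Yan} for all matroids, proved
\begin{equation}\label{eq:matroid}
b_j^2\ge b_{j-1}b_{j+1}\qquad(1\le j\le m-1).
\end{equation}
If $B_{j-1}B_{j+1}=0$, equality just means $B_j=0$. Write $T_J:=\bigcup_{i\in J}T_i$ and $n_J:=\sum_{i\in J}n_i$. If $\rho(T_J)=n_J$, then contracting $T_J$ changes all the $B_j$ by a common factor. So we may assume
\begin{equation}\label{eq:matass}
B_{j-1}B_{j+1}>0,\qquad \rho(T_J)>n_J\quad\text{for all }J\ne\varnothing.
\end{equation}
The \emph{blocks} $F_1,\dots,F_r$ are the sets $T_J$ with $J$ maximal subject to $\rho(T_J)=n_J+1$. A \emph{transversal} of the block $T_J$ is an independent subset with $n_i$ elements in $T_i$ for each $i\in J$. A hyperplane is \emph{active} if it contains an independent set with $j-1$ elements in $R$, $m-j-1$ in $Q$, and $n_i$ in each $T_i$.

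\begin{theorem}[\textbf{Extremals for matroids}]\label{thm:matroid}
Assume \eqref{eq:matass}. Equality holds in \eqref{eq:matroid} if and only if there are $t\in\R$ and functions $\lambda_b:2^{F_b}\to\R$ such that
\begin{enumerate}[(i)]
\item $|R\setminus H|-t\,|Q\setminus H|=\sum_{b:\,F_b\not\subseteq H}\lambda_b(H\cap F_b)$ for every active hyperplane $H$;
\item $\sum_A\lambda_b(\cl(A)\cap F_b)=0$ for every $b$, where $A$ runs over the transversals of $F_b$.
\end{enumerate}
In particular, when there are no blocks, equality holds if and only if $R$ and $Q$ meet the complements of all active hyperplanes in the same proportion.
\end{theorem}

\begin{example}
Take any Latin square of order $n\ge3$, and let $T_1,R,Q$ be its sets of rows, columns and symbols. Let $M$ be the simple rank-three matroid whose nontrivial lines are the $n^2$ triples of the square, and let $n_1=j=1$. There are no blocks. A line through a point of $T_1$ meets $R$ and $Q$ equally often, so equality holds. Indeed, $B_0=B_2=n\binom n2$ and $B_1=n^3-n^2$.
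\end{example}

\subsection{Lorentzian polynomials and the dictionary}
Let $f\ne0$ be a Lorentzian polynomial of degree $d\ge2$ in variables indexed by $E$, and put
\[
\V(y_1,\dots,y_d):=\partial_{y_1}\cdots\partial_{y_d}f.
\]
Fix a collection $C=(c_1,\dots,c_{d-2})$ of nonnegative vectors, with supports $S_1,\dots,S_{d-2}$. Then
\begin{equation}\label{eq:AF}
\V(y,z,C)^2\ge\V(y,y,C)\,\V(z,z,C)\qquad\text{whenever }\V(z,z,C)>0.
\end{equation}
Equality holds exactly when some $y-tz$ lies in
\[
\ker C:=\{x\in\R^E:\V(x,\cdot\,,C)=0\}.
\]

Let $\rho(S)$ be the degree of $f$ in the variables of $S$. For a set $I$ of indices put $S_I:=\bigcup_{i\in I}S_i$ and $\slk(I):=\rho(S_I)-|I|$. Following \cite{SvH}, we call $C$ \emph{critical} if $\slk(I)\ge1$ for all $I\neq\varnothing$, and \emph{supercritical} if $\slk(I)\ge2$ for all $I\ne\varnothing$. Every other case is trivial or reduces to the critical one (Lemma \ref{lem:sub}). The \emph{blocks} $I_1,\dots,I_r$ of a critical collection are the maximal sets of slack $1$, and $F_b:=S_{I_b}$. For $F\subseteq E$ define
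\[
\V^F(y_1,\dots,y_{d-\rho(F)}):=\V(\one_F,\dots,\one_F,y_1,\dots,y_{d-\rho(F)}).
\]
For a collection $D$ we write $D_I$ for its members with index in $I$, and $D_{-I}$ for the others.

\begin{theorem}[\textbf{Extremals of Lorentzian polynomials}]\label{thm:main}
\leavevmode
\begin{enumerate}[(a)]
\item Let $C$ be supercritical. Then $x\in\ker C$ if and only if $x$ lies in the kernel of the Hessian of $\partial_{e_1}\cdots\partial_{e_{d-2}}f$ for every choice of $e_i\in S_i$.
\item Let $C$ be critical. Then $x\in\ker C$ if and only if there are multilinear forms $\lambda_b$ on $\prod_{i\in I_b}\R^{S_i}$, with $\lambda_b(C_{I_b})=0$, such that
\begin{equation}\label{eq:main}
\V(x,\cdot\,,D)=\sum_{b=1}^r\lambda_b(D_{I_b})\,\V^{F_b}(\cdot\,,D_{-I_b})\qquad\text{for all }D\in\prod_i\R^{S_i}.
\end{equation}
\end{enumerate}
\end{theorem}

By multilinearity it is enough to check \eqref{eq:main} on coordinate vectors. It is thus a condition on the quadratic derivatives of $f$, and it involves $C$ only through the supports. The entries of $C$ appear only in the $r$ equations $\lambda_b(C_{I_b})=0$. The translation into combinatorics is as follows.

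\begin{center}
\begin{tabular}{|c|c|c|}\hline
Lorentzian polynomial & Matroid & Poset\\\hline
member of $C$ & copy of $R$, $Q$ or $T_i$ & position in a gap\\
block & one spare unit of rank & one spare element\\
local condition \eqref{eq:main} & counts off active hyperplanes & velocities along contacts\\
$\lambda_b(C_{I_b})=0$ & zero sum over transversals & balance of a block\\\hline
\end{tabular}
\end{center}

\begin{remark}[\textbf{Earlier work}]
The supercritical and critical regimes come from \cite{SvH}. Other geometric counterparts of Theorem \ref{thm:main} are due to Panov \cite{Pan} for mixed discriminants and Hug and Reichert \cite{HR} for Minkowski integrals of polytopes. Very recently, Hu \cite{Hu} treated supercritical nef classes on projective varieties, and \cite{AFgen} treated arbitrary convex bodies. All of these assume a geometric realization. For strictly positive directions, the kernel was determined by Murai, Nagaoka and Yazawa \cite{MNY}. The case $k=0$ of Theorem \ref{thm:matroid} is due to Chan and Pak \cite{CP2}.

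The summation argument in Lemma \ref{lem:key} is in the tradition of Alexandrov's proof, and Lemma \ref{lem:enlarge} is a version of the local Alexandrov--Fenchel inequality of \cite{SvH}. Proposition \ref{prop:coord} is a special case of the polytope theory of \cite{SvH} in a different form. We derive it from Theorem \ref{thm:main}, so the main theorem of \cite{SvH} is not used.
\end{remark}

\begin{remark}[\textbf{Scope}]
The conditions (ii) in Theorems \ref{thm:poset} and \ref{thm:matroid} are identities between counts. Chan and Pak \cite{CP1,CP2} showed that equality in Stanley's inequalities cannot be decided in the polynomial hierarchy unless it collapses, so such identities cannot be expected to disappear. Our results locate them: there is one for each block. We prove no new inequality. In particular, the cross-product conjecture \cite{BFT}, which asserts $N_{00}N_{12}\le N_{01}N_{02}$ for $k=2$, is not settled here.
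\end{remark}

\subsection{Organization of paper}
Section \ref{sec:prelim} collects background, and Section \ref{sec:outline} outlines the argument. Section \ref{sec:split} treats splitting and criticality. Sections \ref{sec:super} and \ref{sec:crit} prove the two parts of Theorem \ref{thm:main}. Section \ref{sec:matroids} is devoted to matroids, and Sections \ref{sec:coord} and \ref{sec:posets} to posets. A notation index follows.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hyperbolic forms}
A symmetric bilinear form is \emph{hyperbolic} if it has at most one positive eigenvalue.

\begin{lemma}\label{lem:hyp}
Let $\mathsf Q$ be hyperbolic, and let $c$ satisfy $\mathsf Q(c,c)\ge0$ and $\mathsf Q(c,\cdot)\ne0$. If $\mathsf Q(x,c)=0$, then $\mathsf Q(x,x)\le0$. If also $\mathsf Q(x,x)=0$, then $\mathsf Q(x,\cdot)$ is a multiple of $\mathsf Q(c,\cdot)$, and it vanishes when $\mathsf Q(c,c)>0$.
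\end{lemma}
\begin{proof}
Suppose $\mathsf Q(x,x)>0$. Then $\mathsf Q$ is negative semidefinite on $x^\perp$, which contains $c$. So $\mathsf Q(c,c)=0$, and by Cauchy--Schwarz $\mathsf Q(c,\cdot)$ vanishes on $x^\perp$. It also vanishes at $x$, a contradiction.

Thus $\mathsf Q$ is negative semidefinite on the hyperplane $c^\perp$. If $\mathsf Q(x,x)=0$, Cauchy--Schwarz shows that $\mathsf Q(x,\cdot)$ vanishes on $c^\perp$, so it equals $\mu\mathsf Q(c,\cdot)$. Evaluating at $c$ gives $\mu\mathsf Q(c,c)=0$.
\end{proof}

Taking $c=z$ and $x=y-tz$, with $t=\mathsf Q(y,z)/\mathsf Q(z,z)$, gives \eqref{eq:AF} and the description of its equality cases by $\ker C$.

\subsection{Lorentzian polynomials}
We use the following facts about a Lorentzian polynomial $f\neq 0$ \cite[\S2]{BH}.
\begin{enumerate}
\item[(L1)] The coefficients of $f$ are nonnegative, and derivatives in nonnegative directions are Lorentzian. In particular $\V(\cdot\,,\cdot\,,C)$ is hyperbolic.
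\item[(L2)] The exponents of $f$ are the integer bases of a polymatroid with rank function $\rho$. In particular $\rho$ is monotone and submodular.
\end{enumerate}
Rado's theorem for polymatroids \cite{McD} turns (L2) into the following criterion; see also \cite{HX}.
\begin{enumerate}
\item[(L3)] For nonnegative vectors, $\V(y_1,\dots,y_d)>0$ if and only if $\rho\big(\bigcup_{i\in I}\operatorname{supp}y_i\big)\ge|I|$ for all $I$.
\end{enumerate}
The basis generating polynomial of a matroid is Lorentzian \cite[Theorem 3.10]{BH}, and there $\rho$ is the matroid rank.

\subsection{Mixed volumes}\label{sec:mv}
For convex bodies in $\R^Y$, $|Y|=d$, we let $\V$ denote $d!$ times the mixed volume. We identify a body with its support function, so that projecting the body onto a subspace restricts the function. We write $\lin K$ for the linear subspace parallel to the affine hull of $K$. See \cite[Chapter 5]{Sch} and \cite[\S4]{SvH} for the following facts.
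\begin{enumerate}
\item[(M1)] The volume of a Minkowski combination of convex bodies is Lorentzian in the coefficients \cite[Theorem 4.1]{BH}. When it is nonzero, $\rho(S)$ is the dimension of the sum of the bodies in $S$.
\item[(M2)] If $F\subseteq Y$, and $K_1,\dots,K_{|F|}$ lie in translates of $\R^F$, then
\[
\V(K_1,\dots,K_d)=\V_F(K_1,\dots,K_{|F|})\,\V^F(K_{|F|+1},\dots,K_d).
\]
Here $\V_F$ is computed in $\R^F$, and $\V^F$ is computed in $\R^{Y\setminus F}$ after projection.
\item[(M3)] Given finitely many polytopes, there is a simple polytope $A$ whose normal fan $\Sigma$ refines all their normal fans. Let $\PL$ be the space of functions that are linear on each cone of $\Sigma$. Its convex members are polytopes, and they form a cone with $A$ in its interior. So $\V$ extends multilinearly to $\PL$, and it vanishes when an argument is linear.
\item[(M4)] Fix a vector $\nu$ on each ray of $\Sigma$, and let $\delta_\nu\in\PL$ be $1$ at $\nu$ and $0$ on the other rays. For polytopes $K_2,\dots,K_d\in\PL$, the number $\V(\delta_\nu,K_2,\dots,K_d)$ is the mixed volume of their faces in direction $\nu$, up to a positive factor depending only on $\nu$. For every convex body $K$,
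\[
\V(K,K_2,\dots,K_d)=\sum_\nu K(\nu)\,\V(\delta_\nu,K_2,\dots,K_d).
\]
In particular, $\V(\cdot\,,\cdot\,,\delta_\nu,K_4,\dots,K_d)$ is hyperbolic, and is nonnegative on pairs of polytopes.
\end{enumerate}
The form $\V^F$ in (M2) differs from the one in the Introduction by a positive constant. Such constants can be absorbed into the $\lambda_b$.

\section{Proof outline}\label{sec:outline}
Expand one member $c_i$ of $C$ in coordinates. If $x\in\ker C$, then $0=\V(x,x,C)$ becomes a sum of nonpositive terms, so each term vanishes. We would like to repeat this with the next member, but replacing $c_i$ by a coordinate vector can destroy criticality. We therefore only change the \emph{weights} of $c_i$, which preserves all slacks, and pass to coordinate vectors at the very end by multilinearity. This proves the supercritical case.

When $i$ lies in a block, changing the weights moves $x$ out of the kernel, but only along one direction attached to that block. Two blocks have independent directions, so the corrections for different blocks cannot interact. This proves the critical case.

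For matroids the theorem applies directly. For posets, the relevant polytopes need not decompose into simpler summands. We first add a cube to each of them, at the price of changing $x$ on rays that play no role. The theorem then lets us replace the polytopes by coordinate segments, which reduces the problem to the plane.

\section{Splitting and notions of criticality}\label{sec:split}
The first lemma is the analogue of (M2) for an arbitrary Lorentzian polynomial.

\begin{lemma}[\textbf{Splitting}]\label{lem:split}
Let $F\subseteq E$ and $p:=\rho(F)$. There is a multilinear form $\V_F$ on $(\R^F)^p$ such that
\[
\V(a_1,\dots,a_p,y_1,\dots,y_{d-p})=\V_F(a_1,\dots,a_p)\,\V^F(y_1,\dots,y_{d-p})
\]
for all $a_i\in\R^F$ and $y_i\in\R^E$. The form $\V^F$ does not depend on the coordinates in $F$. It belongs to the Lorentzian polynomial $\partial_{\one_F}^pf$, whose rank function is $S\mapsto\rho(S\cup F)-p$.
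\end{lemma}
\begin{proof}
Let $\varphi$ be the part of $f$ of degree $p$ in the variables of $F$. Only $\varphi$ survives $p$ derivatives along $\R^F$. So the identity follows once $\varphi$ is shown to be a polynomial in the variables of $F$ times a polynomial in the other variables. This is trivial if $p\in\{0,d\}$.

Otherwise, take strictly positive $a\in\R^F$ and $a'\in\R^{E\setminus F}$, and let $\mathsf Q$ be the Hessian of $\partial_a^{p-1}\partial_{a'}^{d-p-1}\varphi$. Since $\varphi=\lim_{s\to\infty}s^{-p}f(sy_F,y_{E\setminus F})$, the form $\mathsf Q$ is hyperbolic. Its two diagonal blocks vanish, so its off-diagonal block has rank at most one. Thus
\[
\mathsf Q(u,w)\mathsf Q(a,a')=\mathsf Q(u,a')\mathsf Q(a,w)\qquad(u\in\R^F,\ w\in\R^{E\setminus F}).
\]
By Euler's identity, this says that $\partial_u\partial_w\log\varphi=0$ at $(a,a')$. As this holds on the whole positive orthant, $\varphi$ factors.

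The last assertion follows from (L1), and from the fact that a polymatroid has a base that is tight on both $F$ and $S\cup F$.
\end{proof}

By (L2), $\slk$ is a submodular function of $I$.

\begin{lemma}[\textbf{Subcritical collections}]\label{lem:sub}
If some set has negative slack, then $\V(\cdot\,,\cdot\,,C)=0$. Otherwise there is a largest set $I_0$ of slack $0$. With $F:=S_{I_0}$, the form $\V(\cdot\,,\cdot\,,C)$ is a positive multiple of $\V^F(\cdot\,,\cdot\,,C_{-I_0})$, and $C_{-I_0}$ is critical for $\V^F$.
\end{lemma}
\begin{proof}
The first claim is (L3). If all slacks are nonnegative, then submodularity shows that a union of sets of slack $0$ has slack $0$. Apply Lemma \ref{lem:split}. The factor $\V_F(C_{I_0})$ is positive, because $\V(\one_E,\one_E,C)>0$ by (L3). The new slack of a nonempty set $I$ is $\slk(I\cup I_0)\ge1$.
\end{proof}

From now on $C$ is critical. An index is \emph{free} if it lies in no block. For each block put
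\[
s_b:=\one_{F_b},\qquad\gamma_b(C):=\V_{F_b}(s_b,C_{I_b}),\qquad\theta_b(C):=\V^{F_b}(\cdot\,,C_{-I_b}).
\]
So $\gamma_b$ depends only on the members in block $b$, and $\theta_b$ only on those outside it. By Lemma \ref{lem:split},
\begin{equation}\label{eq:theta}
\V(z,\cdot\,,C)=\V_{F_b}(z,C_{I_b})\,\theta_b(C)\qquad\text{for all }z\in\R^{F_b}.
\end{equation}

\begin{lemma}\label{lem:blocks}
\leavevmode
\begin{enumerate}[(i)]
\item The blocks are pairwise disjoint.
\item If $z\ge0$ and $\rho(\operatorname{supp}z)>0$, then $\V(z,\one_E,C)>0$. If $i$ is free, then also $\V(z,c_i,C)>0$.
\item $\gamma_b(C)\neq0$ and $\theta_b(C)\ne0$. For $b\ne b'$, the forms $\theta_b(C)$ and $\theta_{b'}(C)$ are linearly independent.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If two sets of slack $1$ intersect, then their union has slack $1$, by submodularity and criticality.

(ii) Apply (L3). Criticality leaves room for one extra vector in any subcollection. If $i$ is free, every index set containing $i$ has slack at least $2$, which leaves room for both $z$ and a second copy of $c_i$.

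(iii) The first claim follows from (ii) and \eqref{eq:theta} with $z=s_b$. Every index set containing $I_b\cup I_{b'}$ has slack at least $2$, so $\V(s_b,s_{b'},C)>0$ by (L3). Hence $\theta_b(C)$ vanishes at $s_b$ but not at $s_{b'}$, and the reverse holds for $\theta_{b'}(C)$.
\end{proof}

\section{Supercritical collections}\label{sec:super}
Let $\mathcal O$ be the set of collections $D$ of nonnegative vectors with $\operatorname{supp}D_i=S_i$ for all $i$. It is open in $\prod_i\R^{S_i}$, and all its members have the same slacks and blocks as $C$. The next lemma therefore applies to each of them.

\begin{lemma}\label{lem:key}
Let $C$ be critical and $x\in\ker C$. Let $D$ be obtained from $C$ by replacing $c_i$ with any vector of $\R^{S_i}$. Then $\V(x,\cdot\,,D)=0$ if $i$ is free, and $\V(x,\cdot\,,D)\in\R\,\theta_b(C)$ if $i\in I_b$.
\end{lemma}
\begin{proof}
Write $c:=c_i$. For $e\in S_i$ put $\mathsf Q_e:=\V(\cdot\,,\cdot\,,\e_e,C_{-i})$, a hyperbolic form. By linearity it suffices to prove the claim for each $\mathsf Q_e(x,\cdot)$. We may ignore those $e$ with $\rho(\{e\})=0$, since then $\mathsf Q_e=0$. By the symmetry of $\V$,
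\[
\mathsf Q_e(c,\cdot)=\V(\e_e,\cdot\,,C).
\]
This form is nonzero by Lemma \ref{lem:blocks}(ii), and it vanishes at $x$. Lemma \ref{lem:hyp} gives $\mathsf Q_e(x,x)\le0$. But
\[
\sum_{e\in S_i}c(e)\,\mathsf Q_e(x,x)=\V(x,x,C)=0,
\]
so each $\mathsf Q_e(x,x)$ vanishes. By Lemma \ref{lem:hyp} again, $\mathsf Q_e(x,\cdot)$ is a multiple of $\V(\e_e,\cdot\,,C)$. If $i\in I_b$, we conclude by \eqref{eq:theta}. If $i$ is free, then $\mathsf Q_e(c,c)>0$ by Lemma \ref{lem:blocks}(ii), so the multiple is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
The ``if'' part follows by expanding $C$ in coordinates. Conversely, let $x\in\ker C$. All indices are free. Changing one member at a time, Lemma \ref{lem:key} gives $x\in\ker D$ for every $D\in\mathcal O$. The multilinear map $D\mapsto\V(x,\cdot\,,D)$ thus vanishes on an open set, and hence on all of $\prod_i\R^{S_i}$.
\end{proof}

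\section{Critical collections}\label{sec:crit}
A \emph{unit} is a block or a single free index. For a free index $u$ we set $s_u:=0$ and $\theta_u:=0$.

\begin{lemma}\label{lem:unit}
Let $D,D'\in\mathcal O$ differ only within one unit $u$, and let $y\in\ker D$. Then $\V(y,\cdot\,,D')\in\R\,\theta_u(D')$.
\end{lemma}
\begin{proof}
For a free index this is Lemma \ref{lem:key}. For a block, change its members one at a time; the form $\theta_u$ stays fixed. After each change, Lemma \ref{lem:key} and \eqref{eq:theta} allow us to return to the kernel by subtracting a multiple of $s_u$. In the end $y-\mu s_u\in\ker D'$ for some $\mu$, and \eqref{eq:theta} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
For the ``if'' part, set $D=C$ in \eqref{eq:main}. Conversely, let $x\in\ker C$. By Lemma \ref{lem:unit} and multilinearity, there is a multilinear form $\lambda_b$ such that
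\begin{equation}\label{eq:lambda}
\V(x,\cdot\,,B,C_{-I_b})=\lambda_b(B)\,\theta_b(C)\qquad\text{for all }B\in\prod_{i\in I_b}\R^{S_i}.
\end{equation}
Clearly $\lambda_b(C_{I_b})=0$. For $D\in\mathcal O$ put
\[
x_D:=x-\sum_b\frac{\lambda_b(D_{I_b})}{\gamma_b(D)}\,s_b.
\]
By \eqref{eq:theta}, the identity \eqref{eq:main} for $D$ is equivalent to $x_D\in\ker D$. We prove this by induction on the number of units in which $D$ differs from $C$. If there is at most one, it follows from \eqref{eq:lambda} or from Lemma \ref{lem:key}.

Suppose $D$ differs from $C$ in two distinct units $u$ and $u'$. Let $D^u$ be obtained from $D$ by resetting $u$ to its value in $C$. By induction, $x_{D^u}\in\ker D^u$. So $\V(x_{D^u},\cdot\,,D)\in\R\,\theta_u(D)$, by Lemma \ref{lem:unit}. The coefficient of $s_b$ in $x_D$ depends only on block $b$, so $x_D-x_{D^u}\in\R s_u$. Therefore
\[
\V(x_D,\cdot\,,D)\in\R\,\theta_u(D).
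\]
The same holds with $u'$ in place of $u$. By Lemma \ref{lem:blocks}(iii) the two spaces meet only in $0$, so $x_D\in\ker D$.

Thus \eqref{eq:main} holds on $\mathcal O$. Both sides are multilinear in $D$, so it holds everywhere.
\end{proof}

\section{Matroids}\label{sec:matroids}
\begin{proof}[Proof of Theorem \ref{thm:matroid}]
Let $f$ be the basis generating polynomial of $M$. Let $C$ consist of $j-1$ copies of $\one_R$, $m-j-1$ copies of $\one_Q$, and $n_i$ copies of each $\one_{T_i}$. Up to the common factor $m!\prod_in_i!$,
\[
\V(\one_R,\one_R,C)=b_{j+1},\qquad\V(\one_R,\one_Q,C)=b_j,\qquad\V(\one_Q,\one_Q,C)=b_{j-1}.
\]
So equality holds if and only if $x:=\one_R-t\one_Q$ lies in $\ker C$ for some $t$.

By \eqref{eq:matass} and (L3), every index set containing a copy of $\one_R$ or $\one_Q$ has slack at least $2$. It follows that $C$ is critical, and that its blocks consist of all the copies belonging to the blocks $F_b$ of the statement. We normalize $\V^{F_b}$ to be the form of the basis generating polynomial of $M/F_b$.

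Evaluate \eqref{eq:main} at $\e_y$, with $D$ a tuple of coordinate vectors. Let $A$ be the corresponding tuple of elements, and $A_b$ its part in block $b$. By \eqref{eq:lambda}, $\lambda_b(A_b)$ vanishes unless $A_b$ is a transversal. In that case it depends only on $\cl(A_b)\cap F_b$, because $\partial_{A_b}f$ does. With this reading, $\lambda_b(C_{I_b})=0$ is condition (ii). Conversely, any functions as in the statement define multilinear forms in this way.

The $b$th term on the right of \eqref{eq:main} equals $\lambda_b(A_b)$ if the elements of $A$ outside block $b$, together with $y$, form a basis of $M/F_b$. Otherwise it is zero. Hence both sides of \eqref{eq:main} vanish unless $A$ and $y$ form an independent set of size $d-1$.

When they do, their closure $H$ is an active hyperplane, and every active hyperplane arises in this way. The left side is then
\[
\sum_{z\notin H}x(z)=|R\setminus H|-t|Q\setminus H|.
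\]
The $b$th term on the right is present exactly when $H\cup F_b$ spans $M$, that is, when $F_b\not\subseteq H$. In that case $\cl(A_b)\cap F_b=H\cap F_b$, since $\rho(F_b)=|A_b|+1$. So \eqref{eq:main} is condition (i), and Theorem \ref{thm:main} completes the proof.
\end{proof}

\section{Polytopes parallel to coordinate subspaces}\label{sec:coord}
In this section $C=(c_1,\dots,c_{d-2})$ is a collection of polytopes in $\R^Y$ with $\lin c_i=\R^{Y_i}$, where $Y_i\subseteq Y$. We assume that $C$ is critical for the slack $\slk(I)=|\bigcup_{i\in I}Y_i|-|I|$. For a block $I_b$ we now write $F_b:=\bigcup_{i\in I_b}Y_i$. These sets are disjoint, since otherwise the union of two blocks would have slack at most $1$.

Let $Z_v:=[0,\e_v]$, and let $s_b:=\sum_{v\in F_b}Z_v$ be the unit cube of $\R^{F_b}$. Choose $\Sigma$ as in (M3), so that $\PL$ contains all $c_i$ and $Z_v$. Kernels are taken in $\PL$. Define $\gamma_b$ and $\theta_b$ as before, using (M2). Then \eqref{eq:theta} holds for bodies $z$ parallel to $\R^{F_b}$, and Lemma \ref{lem:blocks} holds by the same dimension counts. A ray $\nu$ is \emph{active} for $C$ if $\delta_\nu\notin\ker C$.

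\begin{proposition}\label{prop:coord}
Let $x\in\ker C$. There is $x'\in\PL$, equal to $x$ on all active rays, such that
\begin{enumerate}[(a)]
\item $x'(\e_u-\e_v)=x'(\e_u)+x'(-\e_v)$ whenever $u\ne v$ do not lie in a common $F_b$;
\item $x'(\e_v)+x'(-\e_v)=0$ whenever $v$ lies in no $F_b$;
\item $\V_{F_b}(x'|_{F_b},C_{I_b})=0$ for every $b$, where $x'|_{F_b}$ is the restriction to $\R^{F_b}$.
\end{enumerate}
\end{proposition}

We first show that one member of $C$ can be enlarged.

\begin{lemma}\label{lem:enlarge}
Let $x\in\ker C$, and let $C'$ be obtained by adding $Z:=\sum_{v\in Y_i}Z_v$ to $c_i$. There is $z\in\PL$, vanishing on the rays active for $C$, such that $x+z\in\ker C'$ if $i$ is free, and $x+z\in\ker C'+\R s_b$ if $i\in I_b$.
\end{lemma}
\begin{proof}
Write $c:=c_i$. Translate $c$ so that the origin lies in its relative interior. Let $U\subseteq\ker C$ be the span of the inactive $\delta_\nu$, and let $\mathsf B:=\V(\cdot\,,\cdot\,,A,C_{-i})$, with $A$ as in (M3).

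The form $\mathsf B(c,\cdot)=\V(A,\cdot\,,C)$ is nonzero, and it vanishes on $U+\R x$. By Lemma \ref{lem:hyp}, $\mathsf B$ is negative semidefinite on $U+\R x$. We can therefore project orthogonally: there is $z\in U$ such that $y:=x+z$ satisfies $\mathsf B(y,U)=0$. Note that $y\in\ker C$.

Put $\mathsf Q_\nu:=\V(\cdot\,,\cdot\,,\delta_\nu,C_{-i})$. We claim that $\mathsf Q_\nu(y,y)\le0$ for every ray $\nu$.
\begin{itemize}
\item If $\nu$ is active, then $\mathsf Q_\nu(c,\cdot)=\V(\delta_\nu,\cdot\,,C)$ is nonzero and vanishes at $y$, so Lemma \ref{lem:hyp} applies.
\item If $\nu$ is inactive, then $\mathsf Q_\nu(y,A)=\mathsf B(y,\delta_\nu)=0$. Since $A$ is interior to the cone of polytopes, either $\mathsf Q_\nu=0$ or $\mathsf Q_\nu(A,A)>0$. In the second case Lemma \ref{lem:hyp} applies.
\end{itemize}
Now $\sum_\nu c(\nu)\mathsf Q_\nu(y,y)=\V(y,y,C)=0$. Here $c(\nu)\ge0$, with equality only if $\nu\perp\R^{Y_i}$. So $\mathsf Q_\nu(y,y)=0$ for all rays that are not orthogonal to $\R^{Y_i}$. As $Z$ vanishes on the remaining rays, the hyperbolic form $\mathsf Q:=\V(\cdot\,,\cdot\,,Z,C_{-i})$ satisfies $\mathsf Q(y,y)=0$.

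Moreover, $\mathsf Q(c,\cdot)=\V(Z,\cdot\,,C)$ is nonzero and vanishes at $y$. By Lemma \ref{lem:hyp}, the form $\V(y,\cdot\,,C')=\mathsf Q(y,\cdot)$ is a multiple of $\V(Z,\cdot\,,C)$. If $i$ is free, then $\mathsf Q(c,c)>0$ and the multiple is zero. If $i\in I_b$, it is a multiple of $\theta_b(C)=\theta_b(C')$, and we conclude by \eqref{eq:theta}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coord}]
\emph{Step 1: adding cubes.} Let $n:=d-2$. Enlarge the members of $C$ one at a time, obtaining $C=C^0,C^1,\dots,C^n$. All of these collections have the same slacks. Lemma \ref{lem:enlarge} gives $x_0=x$ and
\[
x_t=x_{t-1}+z_t-w_t\in\ker C^t.
\]
Here $z_t$ vanishes on the rays active for $C^{t-1}$, and $w_t$ is a multiple of $s_b$ if $t\in I_b$ and is zero if $t$ is free. By (M4), enlarging a member can only enlarge the set of active rays. Hence
\[
y_t:=x_n+\sum_{t'>t}w_{t'}=x_t+\sum_{t'>t}z_{t'}\in\ker C^t,
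\]
and $x':=y_0$ agrees with $x$ on the rays active for $C$.

\emph{Step 2: passing to segments.} Apply Theorem \ref{thm:main} to the volume polynomial of the bodies $c_i$, the segments $Z_v$, and finitely many further polytopes that span $\PL$. The $i$th member of $C^n$ is supported on $c_i$ and the $Z_v$ with $v\in Y_i$. We obtain multilinear forms $\lambda_b$, with $\lambda_b(C^n_{I_b})=0$, such that
\begin{equation}\label{eq:seg}
\V(x_n,\cdot\,,D)=\sum_b\lambda_b(D_{I_b})\,\theta_b(D)
\end{equation}
whenever each $D_i$ is a linear combination of $c_i$ and the $Z_v$ with $v\in Y_i$.

\emph{Step 3: proof of (a) and (b).} Let $u\ne v$ not lie in a common $F_b$. A set of slack $1$ lies in a block, so it loses at most one coordinate when $u,v$ are deleted. By Hall's theorem, we can choose distinct coordinates $v_i\in Y_i\setminus\{u,v\}$ for all $i$. Take $D_i:=Z_{v_i}$. Then $\gamma_b(D)=1$, so \eqref{eq:seg} and \eqref{eq:theta} give
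\[
x_n-\sum_b\lambda_b(D_{I_b})s_b\in\ker D.
\]
By (M2), $\V(\cdot\,,\cdot\,,D)$ is the mixed area form of the plane $\R^{\{u,v\}}$. This plane is a union of cones of $\Sigma$, and the kernel of the form consists of the functions that are linear on it, because a polygon is determined up to translation by its edge vectors. So on this plane, $x'$ is a linear function plus multiples of the functions $Z_w$ with $w\in\{u,v\}\cap\bigcup_bF_b$. This gives (a) and (b).

\emph{Step 4: proof of (c).} Fix $b$, and fix a coordinate $w\notin F_b$. For a nonempty set $I$ disjoint from $I_b$ we have $\slk(I\cup I_b)\ge2$. So the sets $Y_i$, $i\in I$, cover at least $|I|+1$ coordinates outside $F_b$. By Hall's theorem, we can take the members of $D_{-I_b}$ to be the segments $Z_v$ with $v\notin F_b\cup\{w\}$.

Evaluate \eqref{eq:seg} at $Z_w$. By (M2) the left side is $\V_{F_b}(x_n|_{F_b},D_{I_b})$. On the right, $\theta_b(D)$ takes the value $1$. Every other $\theta_{b'}(D)$ takes the value $0$, because only $|F_b|-1$ of its arguments have a component in $\R^{F_b}$. So $\lambda_b=\V_{F_b}(x_n|_{F_b},\cdot)$. Together with \eqref{eq:theta}, this yields
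\[
0=\V(y_t,\cdot\,,C^t)=\sum_b\V_{F_b}\big(y_t|_{F_b},C^t_{I_b}\big)\,\theta_b(C^t)\qquad(0\le t\le n).
\]
For $t=n$, every coefficient in this sum is zero. Passing from $t$ to $t-1$ affects at most one coefficient, that of the block containing $t$. That coefficient must remain zero, since the sum vanishes and $\theta_b\ne0$. The case $t=0$ is (c).
\end{proof}

\section{Posets}\label{sec:posets}

\subsection{Linear extensions and mixed volumes}
We recall the construction of \cite{Sta,KS} in the form we need. For $s\in\R^{k+1}$ define $o_s:\hat P\to\R$ by $o_s(x_m):=s_1+\dots+s_m$, $o_s(\hat0):=-L(s)$, and $o_s:=0$ elsewhere. Put $\e_{\hat0}=\e_{\hat1}:=\e_\omega$, and $\e_x:=0$ when $x$ is a pin. For $s\ge0$ let
\[
K(s):=\{\xi\in\R^Y:\text{ the map }\tau(v):=\langle\e_v,\xi\rangle+o_s(v)\text{ is order-preserving on }\hat P\},
\]
and put $K_i:=K(\e_i)$.

In $K_i$ with $i\ge1$, the coordinates outside $\beta_i$ are frozen at $0$ or $1$, and the others range over the order polytope of $\beta_i$. In $K_0$, the interval from $x_0$ to $x_k$ is collapsed to a point and no other coordinate is frozen. Thus $\lin K_i=\R^{\beta_i}$.

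A cover relation $uv$ imposes the inequality
\[
\langle r_{uv},\xi\rangle\le o_s(v)-o_s(u),\qquad r_{uv}:=\e_u-\e_v.
\]
Distinct cover relations that do not join two pins have distinct directions $r_{uv}$. We write $K^g$ for the collection with $g_i$ copies of each $K_i$.

\begin{lemma}\label{lem:dict}
We have $K(s)=\sum_is_iK_i$ for $s>0$. If $g''$ has sum $d$, then $\V(K^{g''})=N(g'')$. If $g'$ has sum $d-1$, then every convex body $K$ satisfies
\begin{equation}\label{eq:flow}
\V(K,K^{g'})=\sum_{uv}K(r_{uv})\,N^{uv}(g').
\end{equation}
\end{lemma}
\begin{proof}
The inclusion $\supseteq$ is clear. The points $o_s(x_m)$ cut $[0,L(s)]$ into intervals of lengths $s_1,\dots,s_k,s_0$, one for each gap. Repeat them with period $L(s)$. Let $\phi_i$ be the continuous function with $\phi_i(0)=0$, slope $1/s_i$ on the intervals of gap $i$, and slope $0$ elsewhere. Then $\sum_is_i\phi_i$ is the identity. If $\tau$ comes from a point of $K(s)$, then $\phi_i\circ\tau$ comes from a point of $K_i$. This proves $\subseteq$.

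Now divide $K(s)$ according to the order of the values of $\tau$. After adding $L(s)$ to the elements that precede $x_0$, the piece belonging to a linear extension with gap sizes $g''$ is a product of simplices, of volume $\prod_is_i^{g''_i}/g''_i!$. Comparing coefficients gives $\V(K^{g''})=N(g'')$.

In the same way, the face $\tau(u)=\tau(v)$ has $(d-1)$-dimensional volume $|r_{uv}|\sum_{g'}N^{uv}(g')\prod_is_i^{g'_i}/g'_i!$. The facet formula for $\V(K,K(s),\dots,K(s))$ now gives \eqref{eq:flow}.
\end{proof}

In particular, \eqref{eq:poset} is an instance of \eqref{eq:AF}. Taking $K$ to be a point in \eqref{eq:flow} gives
\begin{equation}\label{eq:cons}
\sum_{uv}N^{uv}(g')\,r_{uv}=0.
\end{equation}
So the numbers $N^{uv}(g')$ form a flow that is conserved at each element of $Y$; compare \cite{EHS}.

\subsection{Proof of Theorem \ref{thm:poset}}
Let $F_0:=\beta_{J_0}$. By (M2), $\V(\cdot\,,\cdot\,,K^g)$ is a positive multiple of the corresponding form in $\R^{Y\setminus F_0}$. There the collection $C$ consists of the projections of the members of $K^g$ with index outside $J_0$. By Lemma \ref{lem:sub}, $C$ is critical, and its sets $F_b$ are the blocks of Definition \ref{def:posetblocks}.

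Taking $K=[-\e_w,\e_w]$ with $w\in F_0$ in \eqref{eq:flow} shows that no contact meets $F_0$. We therefore work in $\R^{Y\setminus F_0}$, with $\Sigma$ chosen so that $\PL$ contains all the projected $K_i$, and we suppress the positive constant. Comparing \eqref{eq:flow} with (M4) shows that $r_{uv}$ spans an active ray for every contact $uv$.

Put $x:=\sum_ia_iK_i$ and $\bar K:=\sum_iK_i$; the body $\bar K$ is full-dimensional. A contact defines a facet of $K(s)$ for all $s>0$, so by linearity
\[
x(r_{uv})=o_a(v)-o_a(u)\qquad\text{for every contact }uv.
\]

Split $a$-motions correspond to pairs of functions $p^\pm$ on $Y$ that agree outside the blocks, by the rule $\Delta^\pm=o_a+p^\pm$. Here $p^\pm:=0$ at the pins, and $p^\pm:=p^\pm(\omega)$ at $\hat0$ and $\hat1$; the values $\Delta^-(\hat0)$ and $\Delta^+(\hat1)$ play no role. Condition (i) of the theorem reads
\begin{equation}\label{eq:i}
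x(r_{uv})=p^+(u)-p^-(v)\qquad\text{for contacts $uv$ not inside a block.}
\end{equation}
For a contact $uv$, define
\[
\psi_b(uv):=\begin{cases}x(r_{uv})&\text{if }u,v\in F_b,\\ p^+(u)&\text{if only }u\in F_b,\\ -p^-(v)&\text{if only }v\in F_b,\\0&\text{otherwise.}\end{cases}
\]
The function $o_a$ vanishes on the blocks, except that $o_a(\hat0)=-L(a)$. So condition (ii) reads
\begin{equation}\label{eq:ii}
\sum_{uv}W_{uv}\,\psi_b(uv)=0\qquad\text{for every }b.
\end{equation}

\emph{Sufficiency.} Assume \eqref{eq:i} and \eqref{eq:ii}. The value $\psi_b(uv)$ depends only on the projection of $r_{uv}$ to $\R^{F_b}$. Arbitrary values on finitely many directions are attained by a difference of two polytopes. So there is such a difference $\Psi_b$, with both polytopes in $\R^{F_b}$, for which $\Psi_b(r_{uv})=\psi_b(uv)$ on all contacts. By \eqref{eq:flow}, (M2) and \eqref{eq:ii},
\[
\V_{F_b}(\Psi_b,C_{I_b})\,\theta_b(C)(\bar K)=\V(\Psi_b,\bar K,C)=0.
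\]
Since $\theta_b(C)(\bar K)>0$, the first factor vanishes, and so $\V(\Psi_b,\cdot\,,C)=0$. By \eqref{eq:i}, $x-\sum_b\Psi_b$ agrees on all contacts with a linear function. Then \eqref{eq:flow} and \eqref{eq:cons} give $\V(x,K_j,C)=0$ for every $j$. This says that $a$ is null.

\emph{Necessity.} Let $a$ be null. Then $\V(x,x,C)=\V(x,\bar K,C)=0$, while $\V(\bar K,\bar K,C)>0$. So $x\in\ker C$, by Lemma \ref{lem:hyp}. Let $x'$ be given by Proposition \ref{prop:coord}. Put
\[
p^+(w):=x'(\e_w),\qquad p^-(w):=-x'(-\e_w)\qquad(w\in Y\setminus F_0),
\]
and $p^\pm:=0$ on $F_0$. By (b), $p^+=p^-$ outside the blocks. Since $x'=x$ on contacts, (a) gives \eqref{eq:i}. Finally, $\psi_b(uv)$ is the value of $x'|_{F_b}$ at the projection of $r_{uv}$. Hence, by \eqref{eq:flow}, (M2) and (c),
\[
\sum_{uv}W_{uv}\psi_b(uv)=\V_{F_b}(x'|_{F_b},C_{I_b})\,\theta_b(C)(\bar K)=0.
\]
This is \eqref{eq:ii}.\qed

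\subsection{Proof of Theorem \ref{thm:posetsup}}
Without blocks, Theorem \ref{thm:poset} says that $a$ is null if and only if some $a$-motion is constant on the components of the graph of contacts. So (i) and (iii) are equivalent, and (ii) clearly implies (i).

Such a motion exists if and only if the following linear equations hold.
\begin{itemize}
\item $a_{p+1}+\dots+a_q=0$, whenever $x_p$ and $x_q$ are connected and $p<q$.
\item $L(a)=0$, if $\hat0$ and $\hat1$ are connected.
\item $L(a)-o_a(x_p)+o_a(x_q)=0$, whenever $\hat1$ is connected to $x_p$ and $\hat0$ is connected to $x_q$.
\end{itemize}
All their coefficients lie in $\{0,1,2\}$. Suppose $\e_i-t\e_j$ is null. Then $N_{ii}=tN_{ij}=t^2N_{jj}$ and $t>0$. The vector $\e_j$ is not null, so one of the equations involves $a_j$. That equation expresses $t$ as a ratio of two of its coefficients, which proves (ii).

In Stanley's setting $\omega\in F_0$, so $\hat0$ and $\hat1$ have no contacts. Only equations of the first kind occur, and $t=1$.\qed

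\medskip
We close by recovering the supercritical mechanism of \cite{MS} in the language of contacts.

\begin{corollary}
In Stanley's setting, let $(P,g)$ be supercritical, let $1\le\ell<k$, and assume $N_{\ell\ell}N_{\ell+1,\ell+1}>0$. Then $N_{\ell,\ell+1}^2=N_{\ell\ell}N_{\ell+1,\ell+1}$ if and only if $x_\ell$ belongs to no contact.
\end{corollary}
\begin{proof}
An $(\e_\ell-\e_{\ell+1})$-motion is $1$ at $x_\ell$ and $0$ at the other pins. So equality holds if and only if $x_\ell$ is connected to no other pin. By \eqref{eq:cons}, every contact lies on an increasing path of contacts that joins two distinct pins.
\end{proof}

\section*{Notation index}
\begin{itemize}
\item $\hat P$, $\omega$, $Y$, $N(g)$, $N_{ij}$, null vectors: Section 1.2.
\item $N^{uv}$, $W_{uv}$, contacts: Definition \ref{def:contact}. $\beta_i$, $J_0$: Definition \ref{def:posetblocks}.
\item $\V$, $\rho$, $\slk$, $\ker C$, $I_b$, $F_b$, $\V^F$, $D_I$, $D_{-I}$: Section 1.5.
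\item $\Sigma$, $\PL$, $A$, $\delta_\nu$: Section \ref{sec:mv}.
\item $\V_F$, $s_b$, $\gamma_b$, $\theta_b$, free indices: Section \ref{sec:split}. $\mathcal O$: Section \ref{sec:super}.
\item $Z_v$, active rays: Section \ref{sec:coord}. $o_s$, $K_i$, $r_{uv}$: Section \ref{sec:posets}.
\end{itemize}

\end{document}
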